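\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\renewcommand{\theta}{\vartheta}
\newcommand{\de}{\partial}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\sgn}{sgn}

\allowdisplaybreaks

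\begin{document}

\title[Complemented subspaces of $C^2$ in the plane]{Complemented subspaces of $C^2$ in the plane\\ and the cotype of its dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spaces of smooth functions, cotype, complemented subspace, Sobolev space, Zolotarev distance, laminate}

\subjclass[2020]{Primary 46E15. Secondary 46B07, 46E35}


\begin{abstract}
We prove that every finite-dimensional normed space is almost isometric to an almost $1$-complemented subspace of $C^2(\T^2)$ and, more generally, of $C^k(\T^n)$ for all $k,n\ge2$. Hence the duals of these spaces have no finite cotype, which answers in the negative the higher-order version of a question of Bourgain. We also show that the spaces $W^{k,\infty}(\T^n)$ with $k,n\ge2$ are all isomorphic to $W^{2,\infty}(\T^2)$, and that the second-order Zolotarev distance in the plane is universal for finite metric spaces.
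\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The spaces of smooth functions}

Given two integers $k,n\ge1$, the \emph{space of $k$ times continuously differentiable functions} on the torus $\T^n=\R^n/\Z^n$ is the real Banach space $C^k(\T^n)$ with norm
\begin{equation}\label{eqi:norm}
\|f\|_{C^k}=\max_{|\alpha|\le k}\|\de^\alpha f\|_{L^\infty(\T^n)}.
\end{equation}
The same formula, with weak derivatives, gives the norm of the Sobolev space $W^{k,\infty}(\T^n)$.

If $n=1$, then $C^k(\T^n)$ is isomorphic to $C(\T)$. If $n\ge2$, then it is not isomorphic to a space of continuous functions on a compact set, as proved by Henkin~\cite{H67}, nor to a quotient of such a space, as proved by Kislyakov~\cite{K75}. For extensions of these results, and for the failure of local unconditional structure, see~\cite{KP80,KMS12,T21}. In the opposite direction, Bourgain~\cite{B83,B84-DP} showed that spaces of smooth functions keep two features of spaces of continuous functions, namely the Dunford--Pettis property and the weak sequential completeness of the dual. In this paper we deal with a third feature, the cotype of the dual.

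\subsection{The cotype of the dual}

A Banach space $X$ has \emph{cotype} $q\in[2,+\infty)$ if there is $c>0$ such that
\begin{equation*}
\Ex\,\Big\|\sum_{j}\pm x_j\Big\|\ge c\,\Big(\sum_{j}\|x_j\|^q\Big)^{1/q}
\end{equation*}
for all finite families $(x_j)\subset X$, the signs being independent and uniformly distributed. By the Maurey--Pisier Theorem~\cite{MP76}, $X$ has no finite cotype exactly when it contains the spaces $\ell_\infty^m$, $m\in\N$, with uniformly bounded distortion.

Spaces of measures have cotype~$2$, and so does the dual of the disc algebra~\cite{B84-A}. In~\cite{B86}, Bourgain asked whether the dual of the space of Lipschitz functions on the square has finite cotype. We refer to Andoni, Naor and Neiman~\cite[Section~1.5]{ANN18} for the history of this question and for its relation with the linear structure of $C^1$. The question makes sense for every order of smoothness:
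\begin{center}
\emph{for $n\ge2$, does the dual of $C^k(\T^n)$, or of $W^{k,\infty}(\T^n)$, have finite cotype?}
\end{center}
The closest results we know of are Kislyakov's theorem that $C^k(\T^n)^*$ does not embed into an $L^1$ space~\cite{K75}, its quantitative discrete version for $k=1$ by Naor and Schechtman~\cite{NS07}, and the embedding of snowflaked metrics into the $p$-Wasserstein space over $\R^3$, $p>1$, obtained in~\cite{ANN18}. None of them rules out even cotype~$2$.

We answer the question for every $k\ge2$ and every $n\ge2$, down to the smallest case $k=n=2$, by proving the following stronger statement.

\begin{theorem}[Complemented universality]\label{res:main}
Let $k,n\ge2$ and $\eta>0$. For every finite-dimensional normed space $E$ there exist linear operators $J\colon E\to C^k(\T^n)$ and $Q\colon C^k(\T^n)\to E$ such that
\begin{equation*}
QJ=\Id_E\quad\text{and}\quad\|J\|\,\|Q\|\le1+\eta.
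\end{equation*}
The same holds for $W^{k,\infty}(\T^n)$.
\end{theorem}

For $E=\ell_1^m$, the adjoint $Q^*$ embeds $\ell^m_\infty$ into the dual with distortion at most $1+\eta$. We thus get the following answer.

\begin{corollary}[Failure of cotype]\label{res:cotype}
If $k,n\ge2$, then the duals of $C^k(\T^n)$ and of $W^{k,\infty}(\T^n)$ have no finite cotype.
\end{corollary}

In particular, $C^2(\T^2)$ is not isomorphic to a quotient of any space whose dual has finite cotype.

\subsection{Sobolev spaces and Zolotarev distances}

Let $(E_i)_{i\in\N}$ be a sequence of finite-dimensional spaces which is dense, in each dimension, for the Banach--Mazur distance, and in which every term occurs infinitely often. We set $\mathcal C_\infty=(\bigoplus_iE_i)_{\ell_\infty}$. Johnson~\cite{J72} proved that $\mathcal C_\infty$ contains a complemented copy of the dual of every separable Banach space. Our construction identifies the isomorphism class of $W^{k,\infty}(\T^n)$, which turns out to depend neither on $k$ nor on~$n$ in our range.

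\begin{theorem}[The isomorphism class of $W^{k,\infty}$]\label{res:johnson}
If $k,n\ge2$, then $W^{k,\infty}(\T^n)$ is isomorphic to~$\mathcal C_\infty$.
\end{theorem}

Bourgain's question is equivalent to asking whether the $1$-Wasserstein space over the plane fails to contain all finite metric spaces with bounded distortion, see~\cite{ANN18}. The higher-order analogue of the $1$-Wasserstein distance is the \emph{Zolotarev distance}~\cite{Z76}
\begin{equation*}
\zeta_k(\mu,\mu')=\sup\left\{\int_{\R^2}f\,d(\mu-\mu') : f\in C^k(\R^2),\ \sup_{\R^2}\|\nabla^kf\|\le1\right\},
\end{equation*}
where $\|\nabla^kf(z)\|$ is the norm of $\nabla^kf(z)$ as a $k$-linear form on the Euclidean plane. It is finite for compactly supported probability measures having the same moments up to order $k-1$.

\begin{theorem}[Universality of $\zeta_k$ in the plane]\label{res:zolotarev}
Let $k\ge2$ and $\eta>0$. For every finite metric space $(S,\mathsf d)$ there exist $t>0$ and probability measures $(\mu_p)_{p\in S}$ on $[0,1]^2$ such that
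\begin{equation*}
t\,\mathsf d(p,p')\le\zeta_k(\mu_p,\mu_{p'})\le(1+\eta)\,t\,\mathsf d(p,p')
\quad\text{for all}\ p,p'\in S.
\end{equation*}
\end{theorem}

\subsection{The idea of the proof}

We describe the argument informally for $k=n=2$. If $f$ has bounded Hessian and $\lambda$ is large, then the integral of $\de_1\de_2f$ hardly changes when we insert a periodic weight of the form $A(\lambda x)+B(\lambda y)$ with mean~$1$. If we iterate such non-negative weights over many scales, the local averages of $\de_1\de_2f$ form a bounded martingale, whose increments are small at most scales. At a typical scale, therefore, $f$ behaves as if $\de_1\de_2f$ were constant, say zero, outside the \emph{holes} where the weight vanishes. By periodicity, the integrals of $\de_1\de_2f$ over the holes then sum to zero along each row and each column. In other words, they form a circulation on a graph determined by the position of the holes. Circulations on suitable graphs encode any finite-dimensional normed space.

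The obstacle is that the zero set of a non-negative function $A(x)+B(y)$ is a product, so that we cannot choose the graph. We fill the unwanted holes with a small weight~$\eps$. The price is that the operator $\de_1\de_2$ must be tilted into $\de_1(\de_2+\xi\de_1)$, with $\xi$ proportional to~$\eps$. A unit of $\de_1\de_2f$ in a filled hole contributes to the variance of the martingale proportionally to~$\eps$, while the variance of the tilt is proportional to~$\eps^2$. We can thus choose the number of scales large enough to exclude the filled holes, and small enough to keep the total tilt small. In the actual proof we also stretch the pattern vertically, which yields the constant $1+\eta$ and covers all $k\ge2$ at once.

The iteration of oscillating patterns over separated scales goes back to Ornstein's non-inequality~\cite{O62}, and we borrow the point of view of its proofs by laminates and martingales~\cite{CFM05,KK16,KSW17}. We also use a F{\o}lner-type averaging on~$\Z^d$ and, for Theorem~\ref{res:johnson}, the decomposition method of Pe{\l}czy\'nski~\cite{P60}.

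\subsection{Future developments}

Our argument does not cover $k=1$, the case originally considered in~\cite{B86}. Indeed, we need the operator $\de_1^{k-1}\de_2$ to have two characteristic directions, see Lemma~\ref{res:stripes}. Moreover, the proof of Theorem~\ref{res:johnson} uses a compactness property of $W^{k,\infty}(\T^n)$, and so it does not classify the separable spaces $C^k(\T^n)$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the notation and three elementary lemmas. In Section~\ref{sec:pattern}, we encode a finite-dimensional space in a periodic pattern of holes. In Section~\ref{sec:block}, we fill the unwanted holes and build one scale of the construction. In Section~\ref{sec:iteration}, we iterate it. Theorems~\ref{res:main}, \ref{res:johnson} and~\ref{res:zolotarev} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

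\subsection{General notation}

We fix an integer $k\ge2$ and set $\Omega=(0,1)^2$. Points of the plane are written $z=(x,y)$, and $|U|$ is the Lebesgue measure of~$U$. Rectangles and squares have sides parallel to the axes. For a $C^k$ function $f$ of two variables, we let
\begin{equation*}
D_if=\de_1^{k-i}\de_2^if\quad(0\le i\le k),
\qquad
[f]_U=\sup_{U}\|\nabla^kf\|,
\qquad
[f]=[f]_\Omega.
\end{equation*}
At each point we have
\begin{equation}\label{eq:norms}
\max_{0\le i\le k}|D_if|\le\|\nabla^kf\|\le|D_0f|+2^k\max_{1\le i\le k}|D_if|.
\end{equation}
We let $\mathcal P$ be the space of homogeneous polynomials of degree $k$ on $\R^2$, with norm $[\,\cdot\,]$. An element $p\in\mathcal P$ is determined by the constants $D_0p,\dots,D_kp$. We write $\mathcal L(E,\mathcal P)$ for the linear maps from $E$ to $\mathcal P$, with the operator norm. The letter $C$ denotes constants depending on $k$ only.

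\subsection{Charts}

Let $L_s(x,y)=(x+sy,y)$. A \emph{chart} with \emph{shear} $s\in\R$ is a map $\Phi(z)=z_0+rL_sz$, with $r>0$, such that $\Phi(\Omega)\subset\Omega$. The composition of two charts is a chart, and the shears add up. For $f\in C^k(\overline\Omega)$ and $v\in C_c^\infty(\Omega)$, we set
\begin{equation*}
T_\Phi f=r^{-k}f\circ\Phi,
\qquad
U_\Phi v=r^kv\circ\Phi^{-1},
\end{equation*}
the latter being extended by zero outside $\Phi(\Omega)$. Thus $T_\Phi U_\Phi v=v$ and $T_{\Phi\circ\Phi'}=T_{\Phi'}T_\Phi$. By the chain rule,
\begin{equation}\label{eq:chain}
D_iT_\Phi f=\sum_{l=0}^i\binom il s^{i-l}\,(D_lf)\circ\Phi
\end{equation}
and
\begin{equation}\label{eq:distortion}
(1+|s|)^{-k}\,[f]_{\Phi(\Omega)}\le[T_\Phi f]\le(1+|s|)^k\,[f]_{\Phi(\Omega)}.
\end{equation}
Moreover, $[T_\Phi p-p\circ L_s]=0$ for all $p\in\mathcal P$. Finally, we define
\begin{equation}\label{eq:ell}
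\ell(f)=\int_\Omega D_1f\,dz,
\quad\text{so that}\quad
\ell(T_\Phi f)=\fint_{\Phi(\Omega)}(D_1f+s\,D_0f)\,dz.
\end{equation}

\subsection{The operator \texorpdfstring{$D_1$}{D1} and oscillating weights}

\begin{lemma}[Jacobian identity]\label{res:jacobian}
If $\psi\in C_c^\infty(\Omega)$, $f\in C^k(\overline\Omega)$ and $0\le i<k$, then
\begin{equation*}
\int_\Omega\de_1\psi\,D_{i+1}f\,dz=\int_\Omega\de_2\psi\,D_if\,dz.
\end{equation*}
The same holds for smooth functions on a torus $\R^2/M\Z^2$.
\end{lemma}

\begin{proof}
Both sides are equal to $-\int\de_1\de_2\psi\;\de_1^{k-1-i}\de_2^if\,dz$.
\end{proof}

\begin{lemma}[Vertical and horizontal stripes]\label{res:stripes}
Let $A\in L^\infty(\R)$ be periodic with zero mean. There exists $c_A>0$ such that
\begin{equation*}
\left|\int_RA(\lambda x)\,D_1f\,dz\right|+\left|\int_RA(\lambda y)\,D_1f\,dz\right|\le\frac{c_A}\lambda\,[f]
\end{equation*}
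for all rectangles $R\subset\Omega$, all $\lambda>0$ and all $f\in C^k(\overline\Omega)$.
\end{lemma}

\begin{proof}
Let $R=(x_0,x_1)\times(y_0,y_1)$ and $g=\de_1^{k-2}f\in C^2(\overline\Omega)$. The two functions of one variable
\begin{equation*}
\int_{y_0}^{y_1}D_1f\,dy=\de_1g(x,y_1)-\de_1g(x,y_0),
\qquad
\int_{x_0}^{x_1}D_1f\,dx=\de_2g(x_1,y)-\de_2g(x_0,y)
\end{equation*}
are bounded by $[f]$, and their derivatives are bounded by $2[f]$. Since $A$ has a bounded primitive, it suffices to integrate by parts.
\end{proof}

The next lemma will be used to cancel $D_0$ of a function on the set where the construction continues.

\begin{lemma}[Reset]\label{res:reset}
Let $\eta,h\in(0,1)$. There exist $u\in C_c^\infty(\Omega)$ and a finite family of charts $(\Phi_b)_{b\in\mathcal B}$, with zero shear and pairwise disjoint images, such that:
\begin{enumerate}[(i)]
\item $-\eta\le D_0u\le1+\eta$ and $|D_iu|\le\eta$ for $1\le i\le k$;
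\item $[T_{\Phi_b}u-x^k/k!]=0$ for all $b\in\mathcal B$;
\item $\big|\ell(f)-\frac1{\#\mathcal B}\sum_{b}\ell(T_{\Phi_b}f)\big|\le h\,[f]$ for all $f\in C^k(\overline\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n_1\in\N$ is large, there is a smooth $1$-periodic function with zero mean and values in $[-\frac\eta2,1]$ which equals $1$ on $[0,1/n_1]$. We write it as $\Theta^{(k)}$, with $\Theta$ smooth and $1$-periodic. Let $R=(1/n_2,1-1/n_2)^2$, with $n_2\in\N$ so large that $|\Omega\setminus R|\le h/4$, and let $\chi\in C_c^\infty(\Omega;[0,1])$ be equal to $1$ on~$R$. For $\lambda\in n_2\N$, we set $u=\lambda^{-k}\chi\,\Theta(\lambda x)$. Then $D_0u=\chi\,\Theta^{(k)}(\lambda x)+O(1/\lambda)$ and $D_iu=O(1/\lambda)$ for $i\ge1$, which gives~(i) for large~$\lambda$.

Let $A$ be the indicator function of $(0,1/n_1)+\Z$. Up to a null set, $\{z\in R : A(\lambda x)=1\}$ is a union of disjoint open squares of side $1/(n_1\lambda)$, which we write as $\Phi_b(\Omega)$. Then (ii) holds, and
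\begin{equation*}
\frac1{\#\mathcal B}\sum_{b}\ell(T_{\Phi_b}f)=\fint_Rn_1A(\lambda x)\,D_1f\,dz=\fint_RD_1f\,dz+O(1/\lambda)\,[f]
\end{equation*}
by Lemma~\ref{res:stripes}. The last average differs from $\ell(f)$ by at most $2|\Omega\setminus R|\,[f]$, so (iii) holds for large~$\lambda$.
\end{proof}

\section{The periodic pattern}\label{sec:pattern}

In this section and in the next one, we fix $\eta\in(0,1)$ and a space of the form
\begin{equation}\label{eq:E}
E=\ker V\subset\R^m,
\qquad
Ve=\sum_{j=1}^me_jv_j,
\qquad
v_1,\dots,v_m\in\Z^d\setminus\{0\}.
\end{equation}
We endow $\R^m$ and $E$ with the maximum norm $\|\cdot\|$, and $\R^d$ with the Euclidean norm $|\cdot|$. The letter $K$ denotes constants depending on $k$, $V$ and $\eta$ only.

\subsection{Circulations}

Consider the directed graph on $\Z^d$ having an edge $(p,j)$ from $p$ to $p+v_j$ for each $p\in\Z^d$ and $1\le j\le m$. A \emph{circulation} is a finitely supported function $c$ on the edges such that
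\begin{equation}\label{eq:circulation}
\sum_{j=1}^mc(p-v_j,j)=\sum_{j=1}^mc(p,j)
\quad\text{for all}\ p\in\Z^d.
\end{equation}

\begin{lemma}[Almost constant circulations]\label{res:circulation}
There exist a finite set $\Lambda\subset\Z^d$ and circulations $c_e$, depending linearly on $e\in E$, such that $c_e(p,j)=0$ for $p\notin\Lambda$ and
\begin{equation*}
|c_e(p,j)|\le(1+\eta)\|e\|,
\qquad
\frac1{\#\Lambda}\sum_{p\in\Lambda}c_e(p,j)=e_j.
\end{equation*}
\end{lemma}

\begin{proof}
The space $E$ has a basis of integer vectors. For $e$ in this basis, consider a walk starting at the origin and taking $|e_j|$ steps equal to $\sgn(e_j)v_j$ for each~$j$. The walk is closed because $Ve=0$. Counting with sign the passages through each edge, we get a circulation $b_e$ with $\sum_pb_e(p,j)=e_j$. We extend $e\mapsto b_e$ to $E$ by linearity.

For $L\in\N$, let $\chi\colon\Z^d\to[0,1]$ be $\frac1L$-Lipschitz, equal to $1$ on $[-L^2,L^2]^d$ and equal to $0$ outside $[-L^2-L,L^2+L]^d$. Let $\Lambda=\Z^d\cap[-L^2-2L,L^2+2L]^d$ and
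\begin{equation*}
c_e(p,j)=\frac{\#\Lambda}{\sum\chi}\,\sum_{p'\in\Z^d}\chi(p-p')\,b_e(p',j).
\end{equation*}
This is a circulation with $\sum_pc_e(p,j)=\#\Lambda\,e_j$, and it vanishes for $p\notin\Lambda$ if $L$ is large. As $L\to+\infty$, the factor in front tends to~$1$, while the sum equals $\chi(p)e_j+O(1/L)\|e\|$ uniformly in~$p$. Hence any large $L$ works.
\end{proof}

\subsection{Holes}

We fix a compact interval $I\subset(0,1)$ and a smooth function $\theta$, supported in the interior of $I$, such that
\begin{equation*}
|\theta'|\le1
\quad\text{and}\quad
\bar\theta=\int_\R\theta\,dx\ge\frac1{4(1+\eta)}.
\end{equation*}
To do so, it is enough to approximate $\min\{x,1-x\}$ on $[0,1]$. Let $\beta\in C_c^\infty((0,1);[0,1])$ be equal to $1$ near $I$ and have total variation~$2$. The function $\psi(x,y)=(x-\frac12)\beta(x)\beta(y)$ satisfies
\begin{equation}\label{eq:psi}
\de_1\psi=1\ \text{and}\ \de_2\psi=0\ \text{on}\ I\times I,
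\qquad
\|\de_2\psi\|_{L^1}\le\tfrac12.
\end{equation}
For $M\in\N$, the torus $\T_M^2=\R^2/M\Z^2$ is divided into $M^2$ unit \emph{cells} $z_0+[0,1)^2$, with $z_0\in\{0,\dots,M-1\}^2$. The \emph{hole} of such a cell is the square $z_0+I\times I$, and its \emph{bump} is the function $\psi(\cdot-z_0)$. The symbol $\fint$ with no domain stands for the average over~$\T^2_M$.

\begin{proposition}[The periodic pattern]\label{res:pattern}
There exist $M\in\N$, a union of holes $H\subset\T_M^2$, functions $F_e\in C^\infty(\T_M^2)$ depending linearly on $e\in E$, and a map $\Psi=(\Psi_1,\dots,\Psi_m)$, whose components are linear combinations of bumps, with the following properties.
\begin{enumerate}[(i)]
\item $|D_0F_e|\le(1+\eta)\|e\|$, $D_1F_e=0$ outside $H$, and $\int_0^MF_e(x,y)\,dx=0$ for all~$y$.
\item $\fint|\de_2\Psi_j|\le1+\eta$ for all $j$, and $\fint\de_2\Psi\,D_0F_e=e$.
\item $V\de_1\Psi(x,y)=A(x)+B(y)$ on $H$, where $A,B\colon\R/M\Z\to\R^d$ are constant between consecutive integers.
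\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda$ and $c_e$ be as in Lemma~\ref{res:circulation}. We consider only the edges $(p,j)$ with $p\in\Lambda$, and their endpoints. For $M$ large, we can assign distinct columns $x_{p,j}\in\{0,\dots,M-1\}$ to these edges and distinct rows $y_p\in\{0,\dots,M-1\}$ to these endpoints. Each edge $(p,j)$ determines two cells, with corners $(x_{p,j},y_{p+v_j})$ and $(x_{p,j},y_p)$. We call $H^+_{p,j}$ and $H^-_{p,j}$ their holes, and $\psi^+_{p,j}$ and $\psi^-_{p,j}$ their bumps. Since $v_j\ne0$, all these cells are distinct. We let $H$ be the union of the holes~$H^\pm_{p,j}$.

\smallskip

\textit{Step~1: proof of (i)}.
Let $\sigma$ be smooth and non-decreasing, equal to $0$ on the left of $I$ and to $1$ on the right of~$I$. For $y\in[0,M]$, we set
\begin{equation*}
S_{p,j}(y)=2\sigma(y-y_{p+v_j})-2\sigma(y-y_p)+\sgn(y_{p+v_j}-y_p).
\end{equation*}
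This function is smooth on $\R/M\Z$ and $|S_{p,j}|\le1$. We define
\begin{equation*}
g_e(x,y)=\sum_{p,j}c_e(p,j)\,\theta(x-x_{p,j})\,S_{p,j}(y).
\end{equation*}
By~\eqref{eq:circulation}, the sum $\sum_{p,j}c_e(p,j)S_{p,j}$ is constant. Hence the mean $\bar g_e$ of $g_e(\cdot,y)$ does not depend on~$y$. Let $F_e$ be the unique smooth function on $\T_M^2$ with zero mean in $x$ such that $\de_1^{k-1}F_e=g_e-\bar g_e$. Then $D_0F_e=\de_1g_e$ and $D_1F_e=\de_2g_e$. Since the terms of $g_e$ are supported in distinct columns, (i) follows. Moreover,
\begin{equation}\label{eq:masses}
\int_{H^\pm_{p,j}}D_1F_e\,dz=\pm2\bar\theta\,c_e(p,j).
\end{equation}

\textit{Step~2: proof of (ii) and (iii)}.
We define
\begin{equation*}
\Psi_j=\frac{M^2}{4\bar\theta\,\#\Lambda}\sum_{p\in\Lambda}(\psi^+_{p,j}-\psi^-_{p,j}).
\end{equation*}
By~\eqref{eq:psi}, we have $\fint|\de_2\Psi_j|\le1/(4\bar\theta)\le1+\eta$. By Lemma~\ref{res:jacobian}, (i), \eqref{eq:psi} and~\eqref{eq:masses},
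\begin{equation*}
\fint\de_2\Psi_j\,D_0F_e=\fint\de_1\Psi_j\,D_1F_e=\frac1{\#\Lambda}\sum_{p\in\Lambda}c_e(p,j)=e_j.
\end{equation*}
Finally, on the hole lying in the column of $(p,j)$ and in the row of $p'\in\{p,p+v_j\}$, we have
\begin{equation*}
V\de_1\Psi=\frac{M^2}{4\bar\theta\,\#\Lambda}\,\big(2p'-(2p+v_j)\big).
\end{equation*}
Here $2p'$ depends only on the row and $2p+v_j$ depends only on the column, which gives~(iii).
\end{proof}

\section{The building block}\label{sec:block}

We keep the objects of Proposition~\ref{res:pattern} fixed. From now on, $\eps>0$ is the reciprocal of an integer and is sufficiently small in terms of $k$, $V$ and~$\eta$. We stress that the constants $K$ do not depend on~$\eps$.

\subsection{Filling the unwanted holes}

Let $\omega$ be the $1$-periodic function equal to $0$ on $I$ and to $\frac1{2(1-|I|)}$ on $[0,1]\setminus I$. The weight $\nu_0(x,y)=\omega(x)+\omega(y)$ has mean~$1$, vanishes on all the holes, and is at least $\frac12$ elsewhere. Let $\Xi$ be the sum of the bumps of the cells whose holes are \emph{not} contained in~$H$, and set
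\begin{equation*}
\nu=\nu_0+\eps\,\de_1\Xi,
\qquad
\gamma=V\de_1\Psi-A-B+\nu_0\fint(A+B).
\end{equation*}
Then $\nu=0$ on $H$, $\nu=\eps$ on the other holes, and $\nu\ge\frac14$ outside the holes. The function $\gamma$ does not depend on $\eps$, has zero mean and vanishes on~$H$.

On $\T_M^2\setminus H$, we define
\begin{equation*}
\xi=-\eps^3\,\frac{\de_2\Xi}\nu,
\qquad
\rho=\eps^{-2}\,\frac\gamma\nu,
\end{equation*}
and we define $\pi(z)\in\mathcal L(E,\mathcal P)$ by requiring that
\begin{equation}\label{eq:pi}
D_0(\pi(z)e)=0,
\qquad
D_i(\pi(z)e)=\sum_{l=0}^i\binom il\xi(z)^{i-l}\,\eps^{2l}D_lF_e(z)
\quad(1\le i\le k).
\end{equation}
We extend $\xi$, $\rho$ and $\pi$ by zero on~$H$.

\begin{lemma}[Moments]\label{res:moments}
We have $|\xi|+\|\pi\|\le K\eps^3$ and
\begin{equation*}
\fint\nu=1,\quad
\fint\nu\xi=0,\quad
\fint\nu\rho=0,\quad
\fint\nu|\rho|^2\le K\eps^{-5},\quad
\left\|\fint\nu\pi\right\|\le K\eps^6.
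\end{equation*}
\end{lemma}

\begin{proof}
By~\eqref{eq:psi}, $\de_2\Xi$ vanishes on the holes, so that $|\xi|\le K\eps^3$. The three identities follow from the definitions. The bound on $\fint\nu|\rho|^2$ holds because $\nu\ge\eps$ outside~$H$.

Let $\|e\|\le1$. Outside $H$ we have $D_1F_e=0$, and thus
\begin{equation*}
D_1(\pi e)=\xi\,D_0F_e,
\qquad
|D_2(\pi e)-\eps^4D_2F_e|\le K\eps^6,
\qquad
|D_i(\pi e)|\le K\eps^6\quad(i\ge3).
\end{equation*}
In particular $\|\pi\|\le K\eps^3$, and we are left to show that $\fint\nu\xi\,D_0F_e$ and $\fint\nu\,D_2F_e$ vanish. The supports of $\Xi$ and $D_1F_e$ are disjoint. Hence Lemma~\ref{res:jacobian} gives
\begin{equation*}
\fint\de_2\Xi\,D_0F_e=\fint\de_1\Xi\,D_1F_e=0,
\qquad
\fint\de_1\Xi\,D_2F_e=\fint\de_2\Xi\,D_1F_e=0.
\end{equation*}
Finally, $\fint\nu_0\,D_2F_e=0$, because $D_2F_e$ has zero mean in each variable separately.
\end{proof}

For $\lambda\in\eps^{-2}M\N$ and a function $F$ on $\T_M^2$, we write
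\begin{equation*}
F^\lambda(x,y)=F(\lambda x,\eps^2\lambda y),\quad(x,y)\in\Omega,
\end{equation*}
so that $\int_\Omega F^\lambda\,dz=\fint F$.

\begin{lemma}[Homogenization]\label{res:homog}
As $\lambda\to+\infty$, uniformly for $f\in C^k(\overline\Omega)$ with $[f]\le1$, we have
\begin{gather}
\int_\Omega\nu^\lambda\,(D_1f+\xi^\lambda D_0f)\,dz=\ell(f)+o(1),
\label{eq:homog1}\\
\left|V\int_\Omega(\de_2\Psi)^\lambda D_0f\,dz-\int_\Omega(\nu\rho)^\lambda\,(D_1f+\xi^\lambda D_0f)\,dz\right|\le K\eps+o(1).
\label{eq:homog2}
\end{gather}
\end{lemma}

\begin{proof}
The functions $\Xi^\lambda$ and $\Psi^\lambda$ are compactly supported in~$\Omega$. By Lemma~\ref{res:jacobian},
\begin{equation*}
\int_\Omega(\de_1\Xi)^\lambda D_1f\,dz=\eps^2\int_\Omega(\de_2\Xi)^\lambda D_0f\,dz,
\end{equation*}
and the same holds for~$\Psi$. Thus the left-hand side of~\eqref{eq:homog1} equals $\int_\Omega\nu_0^\lambda D_1f\,dz$, and~\eqref{eq:homog1} follows from Lemma~\ref{res:stripes}.

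The difference $V\de_1\Psi-\gamma$ is the sum of a function of $x$ and a function of $y$, both with zero mean. Again by Lemma~\ref{res:stripes},
\begin{equation*}
V\int_\Omega(\de_2\Psi)^\lambda D_0f\,dz
=\eps^{-2}\int_\Omega(V\de_1\Psi)^\lambda D_1f\,dz
=\int_\Omega(\nu\rho)^\lambda D_1f\,dz+o(1).
\end{equation*}
Since $|\nu\rho\,\xi|=\eps^{-2}|\gamma\xi|\le K\eps$, we get~\eqref{eq:homog2}.
\end{proof}

\subsection{From the weight to a family of charts}

Given indexed charts $\Phi_a$, we abbreviate $T_a=T_{\Phi_a}$, $U_a=U_{\Phi_a}$ and $P_a=\Phi_a(\Omega)$.

\begin{proposition}[The building block]\label{res:block}
Let $\eps$ be as above and let $\delta>0$. There exist
\begin{itemize}
\item a finite family of charts $(\Phi_a)_{a\in\mathcal A}$, with shears $\xi_a$ and pairwise disjoint images,
\item weights $w_a>0$ with $\sum_aw_a=1$, vectors $\rho_a\in\R^d$ and maps $\pi_a\in\mathcal L(E,\mathcal P)$,
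\item a linear map $\phi\colon E\to C_c^\infty(\Omega)$ and a function $G\in C_c^\infty(\Omega;\R^m)$ with $\int_\Omega G\,dz=0$,
\end{itemize}
such that, setting $q(f)=\int_\Omega G\,D_0f\,dz$, the following hold for all $f\in C^k(\overline\Omega)$ and $e\in E$.
\begin{enumerate}[(i)]
\item\label{item:mart}
$\big|\ell(f)-\sum_aw_a\,\ell(T_af)\big|\le\delta\,[f]$.
\item\label{item:constraint}
$\big|Vq(f)-\sum_aw_a\rho_a\,\ell(T_af)\big|\le K\eps\,[f]$, $\sum_aw_a\rho_a=0$ and $\sum_aw_a|\rho_a|^2\le K\eps^{-5}$.
\item\label{item:small}
$|\xi_a|+\|\pi_a\|\le K\eps^3$ for all $a$, and $\big|\sum_aw_a\xi_a\big|+\big\|\sum_aw_a\pi_a\big\|\le K\eps^6$.
\item\label{item:phi}
$[\phi e]\le(1+C\eta)\|e\|$ and $[T_a\phi e-\pi_ae]\le\delta\|e\|$ for all~$a$.
\item\label{item:q}
$\|q(f)\|\le(1+\eta)\|D_0f\|_{L^\infty(\Omega)}$ and $\|q(\phi e)-e\|\le\delta\|e\|$.
\item\label{item:fine}
$\|q(v)\|\le\delta\,[v]$ for all $v\in C_c^\infty(\bigcup_aP_a)$.
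\end{enumerate}
The constants $K$ do not depend on $\eps$ or~$\delta$.
\end{proposition}

\begin{proof}
We use three auxiliary parameters. The first is a square $\Omega'\Subset\Omega$, together with a cut-off function $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on~$\Omega'$. The second is a frequency $\lambda\in\eps^{-2}M\N$, and the third is a mesh size $h\in(0,1)$. In this proof, $o(1)$ denotes quantities that can be made arbitrarily small, for fixed $\eps$, by taking first $|\Omega\setminus\Omega'|$ small, then $\lambda$ large, and then $h$ small.

\smallskip

\textit{Step~1: the oscillating functions}.
We set
\begin{equation*}
G=(\de_2\Psi)^\lambda,
\qquad
\phi_0e=\lambda^{-k}\chi\,F_e^\lambda.
\end{equation*}
By the Leibniz rule, uniformly in $\Omega$,
\begin{equation}\label{eq:phi0}
D_i\phi_0e=\eps^{2i}\chi\,(D_iF_e)^\lambda+o(1)\|e\|.
\end{equation}
Clearly $\int_\Omega G\,dz=0$. Proposition~\ref{res:pattern}(ii) gives the first inequality in~\eqref{item:q}, as well as
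\begin{equation}\label{eq:qphi0}
\|q(\phi_0e)-e\|\le o(1)\|e\|.
\end{equation}

\textit{Step~2: discretization}.
Up to a null set, $\Omega'\cap\{\nu^\lambda>0\}$ is a finite union of open rectangles on each of which $\nu^\lambda$, $\xi^\lambda$, $\rho^\lambda$ and $\pi^\lambda$ are Lipschitz. We divide them into rectangles $R$ of diameter at most $h$, and we let $z_R$ be the center of~$R$. We fill each $R$, except for a set of measure at most $h|R|$, with finitely many disjoint images of charts with shear~$\xi^\lambda(z_R)$. This is possible because the translates of a parallelogram tile the plane. Let $(\Phi_c)_c$ be the family of all these charts. For $P_c\subset R$, we set
\begin{equation*}
\xi_c=\xi^\lambda(z_R),\quad
\rho_c=\rho^\lambda(z_R),\quad
\pi_c=\pi^\lambda(z_R),\quad
\kappa_c(e)=(D_0F_e)^\lambda(z_R),\quad
w_c=\frac{\nu^\lambda(z_R)|P_c|}Z,
\end{equation*}
where $Z=1+o(1)$ is such that $\sum_cw_c=1$. If $\Gamma$ is any of the functions $1$, $\xi$, $\rho$, $\xi\rho$, $|\rho|^2$, $\pi$, and $\Gamma_c=\Gamma^\lambda(z_R)$, then
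\begin{equation*}
\Big\|\sum_c\frac{w_c\Gamma_c}{|P_c|}\,\mathbf 1_{P_c}-(\nu\Gamma)^\lambda\Big\|_{L^1(\Omega)}=o(1).
\end{equation*}
In particular $\sum_cw_c\rho_c=o(1)$, and we subtract this vector from each~$\rho_c$. By~\eqref{eq:ell} and Lemmas~\ref{res:moments} and~\ref{res:homog}, the family indexed by $c$ satisfies~\eqref{item:mart}, with $o(1)$ in place of~$\delta$. It also satisfies~\eqref{item:constraint} and~\eqref{item:small}, once the errors $o(1)$ are smaller than~$\eps^6$.

Since $\chi=1$ on $P_c$, from~\eqref{eq:chain}, \eqref{eq:pi} and~\eqref{eq:phi0} we get that
\begin{equation}\label{eq:jet}
\big[T_c\phi_0e-\kappa_c(e)\,x^k/k!-\pi_ce\big]\le o(1)\|e\|
\end{equation}
uniformly in~$c$. Moreover, if $v\in C_c^\infty(\bigcup_cP_c)$, then $|\de_1^{k-1}v|\le h\,[v]$, so that an integration by parts yields
\begin{equation}\label{eq:fine}
\|q(v)\|\le h\,[v]\,\sup_\Omega\|\de_1G\|=o(1)\,[v].
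\end{equation}

\textit{Step~3: reset}.
Let $u$ and $(\Phi_b)_{b\in\mathcal B}$ be given by Lemma~\ref{res:reset} with parameters $\eta$ and~$h$. We let $\mathcal A$ be the set of pairs $a=(c,b)$, and we define
\begin{equation*}
\Phi_a=\Phi_c\circ\Phi_b,\qquad
w_a=\frac{w_c}{\#\mathcal B},\qquad
\rho_a=\rho_c,\qquad
\pi_a=\pi_c,\qquad
\phi e=\phi_0e-\sum_c\kappa_c(e)\,U_cu.
\end{equation*}
Then $\xi_a=\xi_c$ and $T_a=T_bT_c$. By Lemma~\ref{res:reset}(iii) applied to $T_cf$, properties~\eqref{item:mart}--\eqref{item:small} pass to the new family. The second inequality in~\eqref{item:phi} follows from~\eqref{eq:jet} and Lemma~\ref{res:reset}(ii). Property~\eqref{item:fine} follows from~\eqref{eq:fine}. Since $|\kappa_c(e)|\le(1+\eta)\|e\|$ and $[u]\le C$, we have $[\phi e-\phi_0e]\le C\|e\|$. Hence the second inequality in~\eqref{item:q} follows from~\eqref{eq:qphi0} and~\eqref{eq:fine}.

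It remains to estimate $[\phi e]$. On $P_c$ we have
\begin{equation*}
D_0\phi e=\kappa_c(e)\,\big(1-(D_0u)\circ\Phi_c^{-1}\big)+o(1)\|e\|,
\end{equation*}
and $|1-D_0u|\le1+\eta$. Together with~\eqref{eq:phi0}, this gives $|D_0\phi e|\le((1+\eta)^2+o(1))\|e\|$ on~$\Omega$. For $i\ge1$, the chain rule and Lemma~\ref{res:reset}(i) give $|D_iU_cu|\le C(\eta+|\xi_c|)$, so that
\begin{equation*}
|D_i\phi e|\le(K\eps^2+C\eta+o(1))\|e\|.
\end{equation*}
For $\eps$ small we have $K\eps^2\le\eta$, and~\eqref{eq:norms} gives the first inequality in~\eqref{item:phi}.
\end{proof}

\section{The iteration}\label{sec:iteration}

We can now prove the planar statement from which all our results follow.

\begin{theorem}[Complemented copies in the square]\label{res:planar}
Let $k\ge2$, let $\eta\in(0,1)$ and let $E$ be a finite-dimensional normed space. There exist a linear map $J\colon E\to C_c^\infty(\Omega)$ and a function $\mathcal G\in C_c^\infty(\Omega;E)$ such that the operator $Qf=\int_\Omega\mathcal G\,\de_1^kf\,dz$ satisfies $QJ=\Id_E$ and
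\begin{equation*}
[Je]\le(1+\eta)\|e\|,
\qquad
\|Qf\|\le(1+\eta)\|\de_1^kf\|_{L^\infty(\Omega)}+\eta\,[f]
\end{equation*}
for all $e\in E$ and $f\in C^k(\overline\Omega)$.
\end{theorem}

\begin{proof}
It suffices to prove the estimates with $C\eta$ in place of~$\eta$. We argue in six steps.

\smallskip

\textit{Step~1: reduction to~\eqref{eq:E}}.
Fix a basis of~$E$. The norm of $E$ is, up to a factor $1+\eta$, the maximum of the moduli of finitely many linear functionals with rational coefficients. Listing each functional twice, we embed $E$ into some $\ell_\infty^m$ with distortion at most $1+\eta$. The image is a rational subspace, hence the kernel of an integer matrix~$V$. It contains no coordinate vector, so no column of $V$ vanishes. We can thus assume that $E$ is as in~\eqref{eq:E}.

For a small $\eps$, to be fixed at the end, we apply Proposition~\ref{res:block} with
\begin{equation*}
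N=\lfloor\eps^{-11/2}\rfloor
\quad\text{and}\quad
\delta=\eps/N.
\end{equation*}
Below, \eqref{item:mart}--\eqref{item:fine} refer to the items of that proposition.

\smallskip

\textit{Step~2: the stopping time}.
For a word $\ba=(a_1,\dots,a_t)\in\mathcal A^t$, with $t\ge0$, we let $\ba|i=(a_1,\dots,a_i)$ and
\begin{equation*}
\Phi_\ba=\Phi_{a_1}\circ\dots\circ\Phi_{a_t},\quad
w_\ba=\prod_{i=1}^tw_{a_i},\quad
s_\ba=\sum_{i=1}^t\xi_{a_i},\quad
\Pi_\ba e=\sum_{i=1}^t(\pi_{a_i}e)\circ L_{-s_{\ba|i}}.
\end{equation*}
The chart $\Phi_\ba$ has shear $s_\ba$. The sets $P_\ba$ and $P_\bb$ are disjoint unless one word is a prefix of the other. We fix a Euclidean norm on $\R\times\mathcal L(E,\mathcal P)$, independent of $\eps$, such that $|(s,\pi)|\ge\max\{|s|,\|\pi\|\}$. We say that $\ba\in\mathcal A^t$ is \emph{active} if
\begin{equation*}
t<N
\quad\text{and}\quad
|(s_{\ba|i},\Pi_{\ba|i})|\le\eta\ \text{for all}\ i\le t.
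\end{equation*}

Now let $a_1,a_2,\dots$ be independent random letters with law $(w_a)$, and let $(\mathcal F_t)$ be their filtration. We write $\ba_t=(a_1,\dots,a_t)$ and $X_t=(s_{\ba_t},\Pi_{\ba_t})$, and we let $\tau\le N$ be the first time $t$ at which $\ba_t$ is not active. If $|s|\le1$, then $\pi_ae\circ L_{-s-\xi_a}$ and $\pi_ae\circ L_{-s}$ differ by at most $C|\xi_a|\,\|\pi_a\|\,\|e\|$ in~$\mathcal P$. Therefore, by~\eqref{item:small}, on the event $\{t<\tau\}$ we have
\begin{equation*}
|X_{t+1}-X_t|\le K\eps^3,
\qquad
\big|\Ex[X_{t+1}-X_t\mid\mathcal F_t]\big|\le K\eps^6.
\end{equation*}
Since $X_0=0$ and $|X_t|\le1$ for $t<\tau$, it follows that
\begin{equation*}
\Ex|X_\tau|^2=\Ex\sum_{t<\tau}\Big(|X_{t+1}-X_t|^2+2\langle X_t,X_{t+1}-X_t\rangle\Big)\le KN\eps^6\le K\eps^{1/2}.
\end{equation*}
If $\tau<N$, then $|X_\tau|>\eta$. For small $\eps$ this event has probability at most $\frac12$, and so
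\begin{equation}\label{eq:tau}
\sum_{\ba\ \text{active}}w_\ba=\Ex\tau\ge\frac N2.
\end{equation}

\textit{Step~3: the operator $J$}.
We define
\begin{equation*}
Je=\sum_{\ba\ \text{active}}U_\ba\phi e\in C_c^\infty(\Omega).
\end{equation*}
Let $\ba\in\mathcal A^t$ be active, and let $J_\ba e=\sum_{i=1}^tU_{\ba|i-1}\phi e$ be the contribution of its proper prefixes. For $1\le i\le t$, by~\eqref{item:phi} we have
\begin{equation*}
\big[T_{\ba|i}\big(U_{\ba|i-1}\phi e-(\pi_{a_i}e)\circ L_{-s_{\ba|i}}\big)\big]=[T_{a_i}\phi e-\pi_{a_i}e]\le\delta\|e\|.
\end{equation*}
Using~\eqref{eq:distortion} and summing over $i$, we get that
\begin{equation}\label{eq:ancestors}
[J_\ba e-\Pi_\ba e]_{P_\ba}\le2^kN\delta\|e\|=2^k\eps\|e\|.
\end{equation}
Given $z\in\Omega$, let $\ba$ be the longest active word such that $z\in P_\ba$. Then $Je=J_\ba e+U_\ba\phi e$ near~$z$. Since $|s_\ba|\le\eta$ and $\|\Pi_\ba\|\le\eta$, for $\eps\le\eta$ we obtain
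\begin{equation}\label{eq:J}
[Je]\le\big(\eta+2^k\eps+(1+\eta)^k(1+C\eta)\big)\|e\|\le(1+C\eta)\|e\|.
\end{equation}

\textit{Step~4: an approximate left inverse}.
We define $\widetilde Q\colon C^k(\overline\Omega)\to\R^m$ by
\begin{equation*}
\widetilde Qf=\frac1{\Ex\tau}\sum_{\ba\ \text{active}}w_\ba\,q(T_\ba f).
\end{equation*}
Since $D_0T_\ba f=(D_0f)\circ\Phi_\ba$, this is the integral of $D_0f$ against a function in $C_c^\infty(\Omega;\R^m)$. Moreover, by~\eqref{item:q} and~\eqref{eq:tau},
\begin{equation}\label{eq:Q}
\|\widetilde Qf\|\le(1+\eta)\|D_0f\|_{L^\infty(\Omega)}.
\end{equation}
If $\ba$ is active, then on $\Omega$ we can write
\begin{equation*}
T_\ba Je=T_\ba J_\ba e+\phi e+v,
\end{equation*}
where $v\in C_c^\infty(\bigcup_aP_a)$ collects the terms coming from the proper extensions of~$\ba$. By~\eqref{eq:ancestors}, \eqref{eq:J} and~\eqref{item:phi}, we have $[v]\le C\|e\|$, and so $\|q(v)\|\le C\delta\|e\|$ by~\eqref{item:fine}. Since $G$ has zero integral, $q$ vanishes on polynomials of degree at most~$k$. Thus $\|q(T_\ba J_\ba e)\|\le C\eps\|e\|$ by~\eqref{eq:ancestors}. Using~\eqref{item:q} for the remaining term and averaging over $\ba$, we conclude that
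\begin{equation}\label{eq:QJ}
\|\widetilde QJe-e\|\le C\eps\|e\|.
\end{equation}

\textit{Step~5: the range of $\widetilde Q$ is close to $E$}.
We claim that
\begin{equation}\label{eq:VQ}
|V\widetilde Qf|\le K\eps^{1/4}\,[f]
\quad\text{for all}\ f\in C^k(\overline\Omega).
\end{equation}
Assume that $[f]\le1$, and set $Y_t=\ell(T_{\ba_t}f)$. For $t\le\tau$ we have $|s_{\ba_t}|\le\eta+K\eps^3\le2$, so that $|Y_t|\le[T_{\ba_t}f]\le3^k$. By~\eqref{item:mart} applied to $T_{\ba_t}f$, on $\{t<\tau\}$ we have $|\Ex[Y_{t+1}-Y_t\mid\mathcal F_t]|\le3^k\delta$. Hence
\begin{equation}\label{eq:variation}
\Ex\sum_{t<\tau}(Y_{t+1}-Y_t)^2
=\Ex Y_\tau^2-Y_0^2-2\,\Ex\sum_{t<\tau}Y_t(Y_{t+1}-Y_t)
\le9^k(1+2N\delta)\le C.
\end{equation}
Now we apply~\eqref{item:constraint} to $T_{\ba_t}f$. Since $\rho_{a_{t+1}}$ has zero mean and is independent of $\mathcal F_t$, on $\{t<\tau\}$ we get that
\begin{equation*}
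\Big|Vq(T_{\ba_t}f)-\Ex\big[\rho_{a_{t+1}}(Y_{t+1}-Y_t)\mid\mathcal F_t\big]\Big|\le K\eps.
\end{equation*}
We sum over $t<\tau$ and take expectations. By the Cauchy--Schwarz inequality, \eqref{item:constraint} and~\eqref{eq:variation},
\begin{align*}
\Ex\tau\;|V\widetilde Qf|
&\le\Big(\Ex\sum_{t<\tau}|\rho_{a_{t+1}}|^2\Big)^{1/2}\Big(\Ex\sum_{t<\tau}(Y_{t+1}-Y_t)^2\Big)^{1/2}+KN\eps\\
&\le K\,(N\eps^{-5})^{1/2}+KN\eps.
\end{align*}
By~\eqref{eq:tau} and the choice of $N$, this proves~\eqref{eq:VQ}.

\smallskip

\textit{Step~6: conclusion}.
Let $\mathsf P$ be a linear projection of $\R^m$ onto $E$, independent of~$\eps$. Since $\Id-\mathsf P$ vanishes on $\ker V$, we have $\|y-\mathsf Py\|\le K|Vy|$ for all $y\in\R^m$. From~\eqref{eq:Q} and~\eqref{eq:VQ} we deduce that
\begin{equation*}
\|\mathsf P\widetilde Qf\|\le(1+\eta)\|D_0f\|_{L^\infty(\Omega)}+K\eps^{1/4}\,[f].
\end{equation*}
By~\eqref{eq:QJ}, we also have $\|\mathsf P\widetilde QJ-\Id_E\|\le K\eps$. For $\eps$ sufficiently small, the operator $Q=(\mathsf P\widetilde QJ)^{-1}\mathsf P\widetilde Q$ is therefore well defined and has the required properties.
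\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section, we view a function $v\in C_c^\infty(\Omega)$ as a function on $\T^n$ depending only on the first two variables. By~\eqref{eq:norms} and repeated integration from $\de\Omega$, it satisfies $\|v\|_{C^k}\le[v]$. Given a function $f$ on $\T^n$, we let $\bar f$ be the function on $\overline\Omega$ obtained by averaging over the last $n-2$ variables.

\subsection{Complemented universality}

\begin{proof}[Proof of Theorem~\ref{res:main}]
Let $J$ and $Q$ be given by Theorem~\ref{res:planar}. Then $J\colon E\to C^k(\T^n)$ has norm at most $1+\eta$. The map $f\mapsto Q\bar f$ is a left inverse of $J$ and, by~\eqref{eq:norms},
\begin{equation*}
\|Q\bar f\|\le(1+C\eta)\|f\|_{C^k}.
\end{equation*}
Since $Q$ is given by integration against a smooth function, and mollification does not increase the norm~\eqref{eqi:norm}, the same bound holds for $f\in W^{k,\infty}(\T^n)$. As $\eta$ is arbitrary, the conclusion follows.
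\end{proof}

\subsection{The isomorphism class of \texorpdfstring{$W^{k,\infty}$}{W(k,infinity)}}

We use the decomposition method~\cite{P60} in the following form: if each of two Banach spaces $X$ and $Y$ is isomorphic to a complemented subspace of the other, and $Y$ is isomorphic to $\ell_\infty(Y)$, then $X$ and $Y$ are isomorphic.

\begin{proof}[Proof of Theorem~\ref{res:johnson}]
Let $W=W^{k,\infty}(\T^n)$. Since every $E_i$ is repeated infinitely often, $\mathcal C_\infty$ is isometric to $\ell_\infty(\mathcal C_\infty)$. We recall that closed balls of $W$ are compact for uniform convergence.

\smallskip

\textit{Step~1: $\mathcal C_\infty$ is complemented in $W$}.
Let $J_i$ and $Q_i$ be given by Theorem~\ref{res:planar} for $E_i$ and $\eta=\frac12$. Let $(\Phi_i)_{i\in\N}$ be charts with zero shear and disjoint images. We set
\begin{equation*}
\mathbf J\big((e_i)_i\big)=\sum_iU_iJ_ie_i,
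\qquad
\mathbf Qf=(Q_iT_i\bar f)_i.
\end{equation*}
The terms of the series have disjoint supports and tend to zero uniformly, and the partial sums have norm at most $2\sup_i\|e_i\|$ in~$W$. Hence $\mathbf J\colon\mathcal C_\infty\to W$ is bounded. The map $\mathbf Q\colon W\to\mathcal C_\infty$ is bounded by the argument in the previous proof, and $\mathbf Q\mathbf J=\Id$.

\smallskip

\textit{Step~2: $W$ is complemented in $\mathcal C_\infty$}.
Let $W_j\subset W$ be the space of trigonometric polynomials of degree at most $j$ in each variable, and let $\sigma_j\colon W\to W_j$ be the Fej\'er means. Fix a free ultrafilter $\mathcal U$ on~$\N$. The maps
\begin{equation*}
f\mapsto(\sigma_jf)_j
\quad\text{and}\quad
(f_j)_j\mapsto\lim_{\mathcal U}f_j,
\end{equation*}
the limit being uniform, are linear contractions from $W$ to $(\bigoplus_jW_j)_{\ell_\infty}$ and back. Their composition is the identity of~$W$. Finally, we can choose distinct indices $i_j$ such that $W_j$ is $2$-isomorphic to $E_{i_j}$. Thus $(\bigoplus_jW_j)_{\ell_\infty}$, and with it $W$, is isomorphic to a complemented subspace of~$\mathcal C_\infty$.
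\end{proof}

\subsection{The Zolotarev distance}

\begin{proof}[Proof of Theorem~\ref{res:zolotarev}]
The map $p\mapsto\mathsf d(p,\cdot)$ embeds $S$ isometrically into $E^*=\ell_\infty(S)$, where $E=\ell_1(S)$, so we may assume that $S\subset E^*$. Let $J$, $Q$ and $\mathcal G$ be given by Theorem~\ref{res:planar}. For $t>0$ small,
\begin{equation*}
\mu_p=\big(1+(-1)^k\,t\,\de_1^k\langle p,\mathcal G\rangle\big)\,\mathbf 1_\Omega\,dz
\end{equation*}
is a probability measure for each $p\in S$. Integrating by parts, we find that
\begin{equation*}
\int_{\R^2}f\,d(\mu_p-\mu_{p'})=t\,\langle p-p',Qf\rangle
\end{equation*}
for all $f\in C^k(\R^2)$. The bound on $Q$ gives $\zeta_k(\mu_p,\mu_{p'})\le(1+2\eta)\,t\,\|p-p'\|$. Testing with $f=Je$ gives $\zeta_k(\mu_p,\mu_{p'})\ge(1+\eta)^{-1}t\,\|p-p'\|$. The statement follows after renaming $t$ and~$\eta$.
\end{proof}

\end{document}
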